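\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{fed}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem{num}[teo]{}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\J}{\mathbb J}
\newcommand{\ca}{\mathbf a}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\bf Frames with prescribed norms in Banach spaces\\ and the normal basis problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study decompositions of the identity of a Banach space into positive multiples of rank one projections of norm one. In finite dimensions we show that majorization is sufficient to prescribe the coefficients and the spectrum of such a sum, whatever the norm. In particular, every real or complex $d$-dimensional normed space has unit norm tight frames of every length $k\ge d$. This answers a question of Ch\'avez-Dom\'inguez, Freeman and Kornelson.

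In infinite dimensions we construct a Banach space with a Schauder basis whose identity has no such decomposition. Hence this space has no Schauder basis $(x_j)$ with coordinate functionals $(f_j)$ such that $\|x_j\|=\|f_j\|=1$. This solves the normal basis problem in the negative, for real and for complex scalars.
\end{abstract}

\tableofcontents

\section{Introduction}

A norming pair in a Banach space $X$ is a pair $(x,f)\in X\times X^*$ with $\|x\|=\|f\|=f(x)=1$. In a Hilbert space $f$ is determined by $x$, and the expansions
\begin{equation}\label{expansion}
y=\sum_j a_j\,f_j(y)\,x_j\quad (y\in X),\qquad a_j>0,\quad (x_j,f_j)\ \text{norming},
\end{equation}
are the Parseval frames with squared norms $a_j$. In dimension $d$ they exist exactly when $\sum_j a_j=d$ and $\max_j a_j\le1$ \cite{CFKLT}. This is a case of the Schur--Horn theorem; see \cite{BJ} for recent work on its infinite dimensional versions.

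For a general norm much less is known. Auerbach's lemma \cite[1.c.3]{LT} provides a basis of norming pairs in every finite dimensional space. Ch\'avez-Dom\'inguez, Freeman and Kornelson \cite{CFK} extended the frame potential of Benedetto and Fickus \cite{BF} to normed spaces, and studied the expansions \eqref{expansion} with $k$ equal coefficients. They obtained them for every $k\ge d$ in complex spaces with a $1$-unconditional basis, and in some real spaces. They asked whether such expansions exist in every space.

The infinite dimensional version of Auerbach's lemma is a much older question. A Schauder basis is called \emph{normal} if its vectors and its coordinate functionals all have norm one. The normal basis problem asks whether every Banach space with a basis has a normal one (see \cite[Ch.~II, \S2]{Si}). Day \cite{Day} found normal basic sequences in every infinite dimensional space. Pe\l czy\'nski \cite{Pe2} found, in every separable space, fundamental and total biorthogonal systems with $\|x_j\|\,\|f_j\|\le 1+\varepsilon$. In the negative direction, Enflo \cite{En2} showed that the basis constant cannot always be taken close to $1$, and H\'ajek, Kania and Russo \cite{HKR} obtained, under the continuum hypothesis, a nonseparable space without uncountable Auerbach systems. To our knowledge, neither the normal basis problem nor the question in \cite{CFK} has been answered before.

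In this paper we answer both. We show that in finite dimensions the norm is never an obstruction (Theorem \ref{horn} and Corollary \ref{tight}). We then construct a space with a basis that has no expansion \eqref{expansion} at all (Theorem \ref{main}).

In every finite dimensional space we also reach the spectrum given by the solution of the optimal frame completion problem by Massey, Ruiz and Stojanoff \cite{MRS} (see also \cite{FMP}). They minimize a potential over the families with prescribed norms, and find that the spectrum of a minimizer does not depend on the potential. The minimizer splits into blocks, and on each block the spectrum is flattened to its average. Both features have analogues here. In finite dimensions we introduce potentials whose minimizers have a spectrum that depends neither on the potential nor on the norm. In infinite dimensions we split an operator $U$ into blocks and write each block in an equal norm tight frame, so that its diagonal is flattened to its average. These averages are much smaller than the eigenvalues. This allows us to make $U$ nuclear with negative trace while $e^{-tU}$ is contractive, which is incompatible with \eqref{expansion}.

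Some ingredients are borrowed. Maximizing a determinant is Auerbach's idea, and products of minors are standard in the study of moment polytopes \cite{Br,Ne}. The relation between contraction semigroups and norming pairs is due to Lumer and Phillips \cite{LP}. Telescoping traces combined with random signs come from the work of Enflo and Davie on the approximation problem \cite{En1,Da}.

The paper is organized as follows. Section \ref{pre} fixes notation and recalls the results that we quote. In Section \ref{finite} we state the problems and solve the finite dimensional ones. Section \ref{infinite} contains the counterexample. It rests on two estimates, which are proved in Section \ref{tech}.

\section{Preliminaries}\label{pre}

\subsection{General notations}

We write $\I_k=\{1,\dots,k\}$. The sets of nonincreasing and nondecreasing vectors in $\R^d$ are $(\R^d)^\downarrow$ and $(\R^d)^\uparrow$, and $\tr\ca$ is the sum of the entries of a vector $\ca$. Banach spaces may be real or complex unless we specify the field. We write $B_X$ for the closed unit ball of $X$ and $L(X)$ for its bounded operators. For $x\in X$ and $f\in X^*$ we put $(x\otimes f)(y)=f(y)\,x$. Eigenvalues are counted with algebraic multiplicity.

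\subsection{Basic framework of frames in Banach spaces}

\begin{fed}
Let $\ca\in\R^k_{>0}$ and let $\cG=\{(x_j,f_j)\}_{j\in\I_k}$ be a family of norming pairs in $X$. Its \emph{frame operator} with coefficients $\ca$ is
\[
S_{\cG,\ca}=\sum_{j\in\I_k}a_j\;x_j\otimes f_j\ .
\]
It is \emph{tight} if it is a multiple of the identity. If this happens with all $a_j=1$, then $\cG$ is a \emph{unit norm tight frame} of length $k$.
\end{fed}

The partial sum projections of a normal basis are frame operators, and they converge strongly to $I$.

A separable space has the \emph{bounded approximation property} if some sequence of finite rank operators converges strongly to $I$. We need the following theorem, which holds over both fields.

\begin{teo}[\cite{JRZ,Pe1}; see {\cite[1.e.13]{LT}}]\label{bap}
A separable Banach space with the bounded approximation property is isomorphic to a complemented subspace of a Banach space with a Schauder basis.
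\end{teo}

\subsection{Majorization}

For $u,v\in\R^k$ we write $u\prec v$ if $\tr u=\tr v$ and, for every $r$, the sum of the $r$ largest entries of $u$ is at most that of $v$. Nonnegative vectors of different lengths are compared after adding zeros. Recall that $u\prec v$ if and only if $u$ is a convex combination of permutations of $v$ \cite[Ch.~II]{Bh}.

\begin{teo}[{\cite[Theorems 3.7, 4.7 and 4.8]{MRS}}]\label{mrs}
Let $\la\in(\R^d)^\uparrow$ and $\ca\in\R^k_{>0}$. There is $\mu\in(\R^d_{\ge0})^\downarrow$ with $\ca\prec\mu$ such that $\nu(\la,\ca):=\la+\mu$ has the following property. If $S_0$ is a Hermitian $d\times d$ matrix with eigenvalues $\la$ and $g_j\in\C^d$ satisfy $\|g_j\|_2^2=a_j$, then $\nu(\la,\ca)$ is majorized by the eigenvalues of $S_0+\sum_j g_jg_j^*$.
\end{teo}

The statement in \cite{MRS} covers positive definite $S_0$. The general case follows by adding a multiple of $I$.

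\section{Frames with prescribed norms}\label{finite}

\subsection{Presentation of the problems}

\noindent{\bf Main problems.}
\begin{enumerate}
\item[P1.] Does every $d$-dimensional normed space have a unit norm tight frame of every length $k\ge d$?
\item[P2.] Can the optimal Euclidean spectrum $\nu(\la,\ca)$ be reached for every norm?
\item[P3.] Does every Banach space with a basis have a normal basis, or at least an expansion \eqref{expansion}?
\end{enumerate}

In this section we answer P1 and P2. We fix a normed space $X$ of dimension $d$, a basis $\varphi_1,\dots,\varphi_d$ of $X^*$, and the flag
\[
W_0=X,\qquad W_r=\ker\varphi_1\cap\dots\cap\ker\varphi_r\quad(r\in\I_d).
\]
We also fix $\ca\in\R^k_{>0}$ and $\mu\in(\R^d_{\ge0})^\downarrow$ with $\ca\prec\mu$, and we put $\mu_{d+1}=0$.

\subsection{On the structure of the minimizers}

\begin{lem}\label{weights}
There are numbers $w_B\ge0$, indexed by the sets $B\subseteq\I_k$ with $1\le|B|\le d$, such that
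\begin{equation}\label{w}
\sum_{B\ni j}w_B=a_j\quad(j\in\I_k),\qquad \sum_{|B|=r}w_B=\mu_r-\mu_{r+1}\quad(r\in\I_d).
\end{equation}
\end{lem}

\begin{proof}
Since $\ca\prec\mu$, we have $\mu_r=0$ for $r>k$. Adding or deleting zeros, we regard $\mu$ as a vector in $\R^k$. There is a probability $(p_\sigma)$ on the permutations of $\I_k$ such that $a_j=\sum_\sigma p_\sigma\,\mu_{\sigma^{-1}(j)}$. For $|B|=r$ put
\[
w_B=(\mu_r-\mu_{r+1})\sum_{\sigma:\ \sigma(\I_r)=B}p_\sigma\ .
\]
The second identity in \eqref{w} is clear. The first one follows by telescoping, because $j\in\sigma(\I_r)$ if and only if $r\ge\sigma^{-1}(j)$.
\end{proof}

\begin{fed}
For $\mathbf x=(x_1,\dots,x_k)\in X^k$ let $\Delta_B(\mathbf x)=\det\big(\varphi_i(x_j)\big)_{i\in\I_{|B|},\,j\in B}$. The \emph{potential} associated with a family $w$ satisfying \eqref{w} is
\[
P_w(\mathbf x)=-\sum_{B:\ w_B>0}w_B\,\log|\Delta_B(\mathbf x)|\ \in(-\infty,+\infty]\ .
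\]
\end{fed}

The $\Delta_B$ are nonzero polynomials, so $P_w$ is finite at some point of $(B_X)^k$. It is lower semicontinuous, and hence it attains a finite minimum on $(B_X)^k$.

\begin{pro}\label{structure}
Let $\mathbf x$ be a local minimizer of $P_w$ on $(B_X)^k$ with $P_w(\mathbf x)<\infty$. Then there are $f_j\in X^*$ such that $\cG=\{(x_j,f_j)\}_{j\in\I_k}$ consists of norming pairs and
\[
S_{\cG,\ca}=\sum_{B:\ w_B>0}w_B\,Q_B\ ,
\]
where $Q_B$ is the projection onto $\operatorname{span}\{x_j:j\in B\}$ along $W_{|B|}$.
\end{pro}

\begin{proof}
We only consider sets with $w_B>0$. For these sets $\Delta_B(\mathbf x)\ne0$, so $Q_B$ is well defined. For $j\in B$ and $y\in X$, let $g_{B,j}(y)$ be the value of $\Delta_B$ after replacing $x_j$ by $y$, divided by $\Delta_B(\mathbf x)$. This is a linear functional that vanishes on $W_{|B|}$, and $g_{B,j}(x_l)=\delta_{jl}$ for $l\in B$. Hence $Q_B=\sum_{j\in B}x_j\otimes g_{B,j}$. Put
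\[
f_j=\frac1{a_j}\sum_{B\ni j}w_B\,g_{B,j}\ .
\]
Then $\sum_j a_j\,x_j\otimes f_j=\sum_Bw_BQ_B$, and $f_j(x_j)=1$ by \eqref{w}.

Let $y\in B_X$ and replace $x_j$ by $(1-t)x_j+ty$, for small $t\ge0$. If $j\in B$, this multiplies $\Delta_B$ by $1+t\,(g_{B,j}(y)-1)$. The derivative of $P_w$ at $t=0$ is therefore $a_j(1-\re f_j(y))$, and it must be nonnegative. Thus $\|f_j\|\le1$. Since $\|x_j\|\le1$ and $f_j(x_j)=1$, the pair $(x_j,f_j)$ is norming.
\end{proof}

\begin{teo}\label{horn}
There is a family $\cG$ of $k$ norming pairs such that $S=S_{\cG,\ca}$ is diagonalizable, has eigenvalues $\mu$, and satisfies
\begin{equation}\label{flag}
(S-\mu_rI)\,W_{r-1}\subseteq W_r\qquad(r\in\I_d).
\end{equation}
\end{teo}

\begin{proof}
Apply Proposition \ref{structure} to a minimizer of any potential $P_w$. Let $y\in W_{r-1}$. Then $Q_By=0$ whenever $|B|<r$, and $\sum_{|B|\ge r}w_B=\mu_r$. Hence
\[
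(S-\mu_rI)\,y=\sum_{|B|\ge r}w_B\,(Q_B-I)\,y\ .
\]
Let $r'\in\I_d$ be the largest index with $\mu_{r'}=\mu_r$. By \eqref{w}, $w_B=0$ for $r\le|B|<r'$. Since $Q_B-I$ has range $W_{|B|}$, we get $(S-\mu_rI)W_{r-1}\subseteq W_{r'}$. This proves \eqref{flag}, so the eigenvalues of $S$ are $\mu$. It also shows that the product of the operators $S-cI$, over the distinct entries $c$ of $\mu$, maps $X$ into $W_d=\{0\}$. Thus $S$ is diagonalizable.
\end{proof}

\subsection{Tight frames and optimal completions}

\begin{cor}\label{tight}
If $\max_ja_j\le\frac1d\tr\ca$, then every $d$-dimensional normed space has a tight frame operator with coefficients $\ca$. For every $k\ge d$ it has a unit norm tight frame of length $k$ in which any $d$ of the vectors form a basis.
\end{cor}

\begin{proof}
The hypothesis says that $\ca$ is majorized by the constant vector $\mu\in\R^d$ with the same trace, so Theorem \ref{horn} applies. For the second assertion take $w_B=\binom{k-1}{d-1}^{-1}$ if $|B|=d$, and $w_B=0$ otherwise. At a minimizer of $P_w$ all the $d\times d$ determinants are nonzero.
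\end{proof}

The hypothesis on $\ca$ is necessary in Euclidean space, so it cannot be weakened.

\begin{cor}
Let $S_0\in L(X)$ have real eigenvalues $\la\in(\R^d)^\uparrow$, and let $\ca\in\R^k_{>0}$. There is a family $\cG$ of norming pairs such that $S_0+S_{\cG,\ca}$ has eigenvalues $\nu(\la,\ca)$.
\end{cor}

\begin{proof}
Triangularize $S_0$ by choosing the flag so that $(S_0-\la_rI)W_{r-1}\subseteq W_r$ for all $r$. Apply Theorem \ref{horn} to this flag and to the vector $\mu$ of Theorem \ref{mrs}. By \eqref{flag}, the sum is triangular with diagonal $\la+\mu$.
\end{proof}

\section{A space with a basis and no normal basis}\label{infinite}

We now turn to P3. The obstruction is the following.

\begin{pro}\label{obstruction}
Let $X$ be a Banach space and let $U=\sum_iy_i\otimes g_i\in L(X)$, where $\sum_i\|y_i\|\,\|g_i\|<\infty$. Assume that
\[
\|e^{-tU}\|\le1\quad(t\ge0)\qquad\text{and}\qquad\re\sum_ig_i(y_i)<0\ .
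\]
Then no sequence of frame operators in $X$ converges strongly to $I$.
\end{pro}

\begin{proof}
If $(x,f)$ is a norming pair, then $\re f(e^{-tU}x)\le1$ for $t\ge0$, with equality at $t=0$. Hence $\re f(Ux)\ge0$. For a frame operator $S=\sum_ja_j\,x_j\otimes f_j$ it follows that
\[
\re\sum_ig_i(Sy_i)=\sum_ja_j\re f_j(Ux_j)\ge0\ .
\]
A sequence of frame operators converging strongly to $I$ would be uniformly bounded. Dominated convergence would then give $\re\sum_ig_i(y_i)\ge0$, a contradiction.
\end{proof}

By Auerbach's lemma there is no such $U$ in finite dimensions. We construct one by prescribing its eigenvalues first and choosing the norm afterwards.

\begin{num}[Fixed data and notations]\label{data}
From now on $C$ denotes an absolute constant, which may change from line to line.
\begin{enumerate}
\item Let $\J=\{n\in\Z:|n|\ge3\}$ and $J_k=\{n\in\J:|n|\le4^k\}$ for $k\ge0$. Thus $J_0=\varnothing$.
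\item Let $p(u)=\sqrt{|u|}+iu$ for $u\in\R$. For $n\in\J$ put $p_n=p(n)$ and $\la_n=1/p_n$. Then
\begin{equation}\label{rela}
|\la_n|\le1,\qquad \re\la_n=\frac1{\sqrt{|n|}\,(|n|+1)}\ .
\end{equation}
\item For $k\ge0$ define
\[
\rho_k(n)=\frac1{p_n}-\frac1{p_n+2^k}\quad(n\in J_k),\qquad\rho_k(n)=0\quad(n\in\J\setminus J_k).
\]
\item The \emph{blocks} are the sequences $h_k=\rho_k-\rho_{k-1}$, for $k\ge1$. The block $h_k$ is supported in $J_k$. Since $\rho_0=0$, we have
\begin{equation}\label{telescope}
\sum_{k\ge1}h_k(n)=\la_n\qquad(n\in\J).
\end{equation}
\end{enumerate}
\end{num}

The first estimate says that the entries of each block nearly cancel, and that this cancellation persists along the semigroup.

\begin{pro}\label{blocks}
For every $k\ge1$:
\begin{enumerate}
\item $\|h_k\|_1\le C$ and $\|h_k\|_2\le C\,2^{-k/2}$.
\item $\big|\sum_nh_k(n)\,e^{-t\la_n}\big|\le C\,2^{-k/2}$ for all $t\ge0$.
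\end{enumerate}
Moreover, $\tau:=\sum_{k\ge1}\sum_nh_k(n)$ satisfies $\re\tau\le2\sqrt2-\pi<0$.
\end{pro}

\begin{proof} See Section \ref{proofblocks}. \end{proof}

To exploit the cancellation we replace the canonical basis of $\ell_2(J_k)$ by a tight frame of sign vectors $\xi$. Every diagonal operator $D$ has a constant diagonal in such a frame, since $\langle D\xi,\xi\rangle=\tr D$. The second estimate says that the off-diagonal entries can be kept small as well.

\begin{pro}\label{flat}
There are pairwise disjoint finite sets $\Omega_k$, $k\ge1$, and vectors $\xi_\omega\in\{\pm1\}^{J_k}$ for $\omega\in\Omega_k$, extended by zero to $\J$, with the following properties.
\begin{enumerate}
\item $|\Omega_k|^{-1}\sum_{\omega\in\Omega_k}\xi_\omega(n)\,\xi_\omega(m)=\delta_{nm}$ for all $n,m\in J_k$.
\item For all $k,l\ge1$, $\omega\in\Omega_k$, $\omega'\in\Omega_l$ and $t\ge0$,
\begin{equation}\label{kernel}
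\Big|\sum_nh_k(n)\,e^{-t\la_n}\,\xi_\omega(n)\,\xi_{\omega'}(n)\Big|\le C\,\sqrt{kl}\ \,2^{-k/2}\ .
\end{equation}
\end{enumerate}
\end{pro}

\begin{proof} See Section \ref{proofflat}. \end{proof}

\begin{teo}\label{spaceY}
There is a separable complex Banach space $Y$ with the bounded approximation property, and an operator $U\in L(Y)$ that satisfies the hypotheses of Proposition \ref{obstruction}.
\end{teo}

\begin{proof}
Let $c_{00}$ be the space of finitely supported complex sequences on $\J$, with canonical basis $(e_n)$. For $y\in c_{00}$, $t\ge0$ and $\omega\in\Omega_k$, put
\[
(T_ty)(n)=e^{-t\la_n}y(n),\qquad g_\omega(y)=\sum_nh_k(n)\,\xi_\omega(n)\,y(n)\ .
\]
By item 1 of Proposition \ref{flat},
\begin{equation}\label{blockrep}
\frac1{|\Omega_k|}\sum_{\omega\in\Omega_k}g_\omega(y)\,\xi_\omega=\big(h_k(n)\,y(n)\big)_{n\in\J}\ .
\end{equation}

\smallskip\noindent\emph{The norm.} Let $b_k=\sqrt k\ 2^{-k/2}$ and define
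\[
\|y\|=\sup\big\{\,b_k^{-1}\,|g_\omega(T_ty)|\ :\ k\ge1,\ \omega\in\Omega_k,\ t\ge0\,\big\}\ .
\]
The Cauchy--Schwarz inequality and Proposition \ref{blocks} give $\|y\|\le C\|y\|_2<\infty$. If $\|y\|=0$, then \eqref{blockrep} and \eqref{telescope} give $\la_ny(n)=0$ for all $n$, so $y=0$. Let $Y$ be the completion of $c_{00}$ for this norm.

Since $T_sT_t=T_{s+t}$, every $T_t$ extends to a contraction of $Y$. For $\omega\in\Omega_k$ we have
\[
\|g_\omega\|\le b_k\qquad\text{and}\qquad\|\xi_\omega\|\le C\sqrt k\ .
\]
The first inequality holds by the definition of the norm, and the second one is \eqref{kernel}.

\smallskip\noindent\emph{The operator.} Define
\[
U=\sum_{k\ge1}\ \frac1{|\Omega_k|}\sum_{\omega\in\Omega_k}\xi_\omega\otimes g_\omega\ .
\]
The norms of the rank one terms add up to at most $C\sum_kk\,2^{-k/2}<\infty$. By \eqref{blockrep} and \eqref{telescope}, $Ue_n=\la_ne_n$. Therefore $e^{-tU}$ agrees with $T_t$ on $c_{00}$, and so $\|e^{-tU}\|\le1$ for $t\ge0$. Since $\xi_\omega(n)^2=1$ on $J_k$,
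\[
\sum_{k\ge1}\frac1{|\Omega_k|}\sum_{\omega\in\Omega_k}g_\omega(\xi_\omega)=\sum_{k\ge1}\sum_nh_k(n)=\tau\ ,
\]
and $\re\tau<0$.

\smallskip\noindent\emph{The approximation property.} For $m\ge1$, the operator $(I+mU)^{-1}=\int_0^\infty e^{-t}e^{-tmU}\,dt$ is a contraction. Hence
\[
R_m=I-(I+mU)^{-1}=mU\,(I+mU)^{-1}
\]
has norm at most $2$. Also $R_me_n=\frac{m\la_n}{1+m\la_n}\,e_n\to e_n$, so $R_m\to I$ strongly. Since $U$ is a norm limit of finite rank operators, so is each $R_m$. Finite rank operators $F_m$ with $\|F_m-R_m\|\le1/m$ converge strongly to $I$.
\end{proof}

We can now prove the main result.

\begin{teo}\label{main}
Over each of the fields $\R$ and $\C$ there is a Banach space $X$ with a Schauder basis in which no sequence of frame operators converges strongly to the identity. In particular, $X$ has no expansion \eqref{expansion} and no normal basis.
\end{teo}

\begin{proof}
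Let $Y$ and $U$ be as in Theorem \ref{spaceY}. By Theorem \ref{bap} there is a complex Banach space $Z$ such that $X=Y\oplus Z$, with the norm $\|y\|+\|z\|$, has a basis $(v_j)$. The operator $U\oplus0$ satisfies the hypotheses of Proposition \ref{obstruction}, because $e^{-t(U\oplus0)}=e^{-tU}\oplus I$. This proves the complex case.

Now regard $X$ as a real space. It has the basis $v_1,iv_1,v_2,iv_2,\dots$ A complex rank one operator can be written as
\[
y\otimes g=y\otimes\re g+(iy)\otimes\im g\ ,
\]
and $\re g(y)+\im g(iy)=2\re g(y)$. Thus $U\oplus0$ also satisfies the hypotheses of Proposition \ref{obstruction} over $\R$.
\end{proof}

\begin{rem}
The proof uses the convergence of the expansion. It does not decide the related question of whether every separable space has a fundamental and total biorthogonal system of norming pairs, where no convergence is required.
\end{rem}

\section{Proofs of some technical results}\label{tech}

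We keep the notations of \ref{data}.

\subsection{Proof of Proposition \ref{blocks}}\label{proofblocks}

Fix $k\ge1$, and put $N=2^{k-1}$ and
\[
H(z)=\frac1{z+N}-\frac1{z+2N}=\frac N{(z+N)(z+2N)}\ .
\]
For $\re z\ge0$ we have
\begin{equation}\label{H}
|H(z)|\le\frac N{N^2+(\im z)^2},\qquad |H(z)|\le\frac N{|z|^2},\qquad|H'(z)|\le\frac2N\,|H(z)|\ .
\end{equation}
The numbers $h_k(n)$ and $H(p_n)$ differ only because $\rho_k$ and $\rho_{k-1}$ were truncated. Since $|1/p_n-1/(p_n+s)|\le s/n^2$ for $s\ge0$,
\begin{equation}\label{trunc}
\sum_{n\in\J}|h_k(n)-H(p_n)|\le\sum_{|n|>4^k}\frac{2^k}{n^2}+\sum_{|n|>4^{k-1}}\frac{2^{k-1}}{n^2}\le6\cdot2^{-k}\ .
\end{equation}
By \eqref{H}, $\sum_n|H(p_n)|\le\pi$ and $\sum_n|H(p_n)|^2\le\pi/N$. Together with \eqref{trunc}, this proves item 1.

\medskip\noindent\emph{Item 2.} Fix $t\ge0$ and let $G(z)=H(z)\,e^{-t/z}$. This function is holomorphic for $\re z>0$, where $|G|\le|H|$. By \eqref{trunc} it suffices to show that $|\sum_{n\in\J}G(p_n)|\le CN^{-1/2}$. We compare the sum with an integral, using that
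\begin{equation}\label{int}
\int_\R\frac N{N^2+u^2}\,\frac{du}{\sqrt{|u|}}\le C\,N^{-1/2}\ .
\end{equation}

Consider the contour formed by the two arcs $\{p(u):|u|\ge3\}$ and the vertical segment joining $p(-3)$ to $p(3)$. It lies in the open right half-plane, where $|G(z)|\le N/|z|^2$. By Cauchy's theorem, the integral of $G$ along this contour is zero. The segment contributes at most $6/N$, and $|p'(u)-i|=\frac12|u|^{-1/2}$. Hence \eqref{H} and \eqref{int} give
\begin{equation}\label{cauchy}
\Big|\int_{|u|\ge3}G(p(u))\,du\Big|\le\frac6N+\int_{|u|\ge3}|G(p(u))|\;|p'(u)-i|\,du\le C\,N^{-1/2}\ .
\end{equation}

Next, $G'(z)=\big(H'(z)+tz^{-2}H(z)\big)e^{-t/z}$. The inequality $te^{-\alpha t}\le1/\alpha$, with $\alpha=\re z/|z|^2$, yields
\[
\big|t\,z^{-2}e^{-t/z}\big|\le\frac1{\re z}\ .
\]
For $|u|\ge3$ we have $\re p(u)=\sqrt{|u|}$ and $|p'(u)|\le2$. Therefore
\[
\Big|\frac d{du}\,G(p(u))\Big|\le\frac{2N}{N^2+u^2}\Big(\frac2N+\frac1{\sqrt{|u|}}\Big)\ .
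\]
Compare $G(p_n)$ with the integral over $[n,n+1]$ if $n\ge3$, and over $[n-1,n]$ if $n\le-3$. We obtain
\[
\Big|\sum_{n\in\J}G(p_n)-\int_{|u|\ge3}G(p(u))\,du\Big|\le\int_{|u|\ge3}\Big|\frac d{du}\,G(p(u))\Big|\,du\le C\,N^{-1/2}\ .
\]
Together with \eqref{cauchy}, this proves item 2. The constants do not depend on $t$.

\medskip\noindent\emph{The sign of $\re\tau$.} The series defining $\tau$ converges by item 2 with $t=0$. Its $K$-th partial sum is $\sum_n\rho_K(n)$. With $M=2^K$, the real part of this partial sum is
\[
\sum_{n\in J_K}\re\la_n\ -\ \sum_{n\in J_K}\frac{M+\sqrt{|n|}}{(M+\sqrt{|n|}\,)^2+n^2}\ .
\]
By \eqref{rela}, the first sum is at most $2\int_2^\infty u^{-3/2}\,du=2\sqrt2$.

The terms of the second sum are positive. Fix $R>0$. For large $K$, the set $J_K$ contains all $n\in\J$ with $|n|\le RM$. Uniformly in these $n$, the corresponding terms are
\[
\frac{1+o(1)}M\cdot\frac1{1+(n/M)^2}\qquad(K\to\infty),
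\]
so their sum tends to $2\arctan R$. As $R$ is arbitrary, the lower limit of the second sum is at least $\pi$. Hence $\re\tau\le2\sqrt2-\pi$. \qed

\subsection{Proof of Proposition \ref{flat}}\label{proofflat}

Let $\Omega_k=\{k\}\times\mathbb F_2^{7k}$. For $k\ge1$ and $n\in J_k$, choose $v_k(n)\in\mathbb F_2^{7k}$ and $\varepsilon_k(n)\in\{\pm1\}$ uniformly at random, all choices being independent. For $\omega=(k,\theta)$ put
\[
\xi_\omega(n)=\varepsilon_k(n)\,(-1)^{\theta\cdot v_k(n)}\qquad(n\in J_k).
\]

By the orthogonality of characters, item 1 holds as soon as every map $v_k$ is injective. Since $|J_k|\le2\cdot4^k$, the probability that some $v_k$ is not injective is at most
\begin{equation}\label{prob1}
\sum_{k\ge1}2\cdot16^k\cdot2^{-7k}=\frac27\ .
\end{equation}

If $\omega=\omega'$, then \eqref{kernel} is item 2 of Proposition \ref{blocks}. So let $\omega\in\Omega_k$ and $\omega'\in\Omega_l$ be different. The products $\xi_\omega(n)\xi_{\omega'}(n)$, for $n\in J_k\cap J_l$, are independent uniform signs. If $k\ne l$, this is due to the factors $\varepsilon_k(n)\varepsilon_l(n)$. If $k=l$, the products equal $(-1)^{(\theta+\theta')\cdot v_k(n)}$ with $\theta+\theta'\ne0$.

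Denote the sum in \eqref{kernel} by $\Sigma_{\omega,\omega'}(t)$. Hoeffding's inequality \cite{Ho}, applied to its real and imaginary parts, gives
\[
\mathbb P\big(\,|\Sigma_{\omega,\omega'}(t)|>s\,\|h_k\|_2\,\big)\le4\,e^{-s^2/4}\qquad(s>0,\ t\ge0).
\]
We use it with $s=8\sqrt{k+l}$ and with $t$ in the grid
\[
\mathcal T_k=2^{-k}\Z\cap[0,\,2\cdot16^k]\ ,
\]
which has at most $2^{7k}$ points. For fixed $k$ and $l$ there are at most $2^{14(k+l)}$ triples $(\omega,\omega',t)$. The probability that the bound fails for some triple, for some $k$ and $l$, is thus at most
\[
\sum_{k,l\ge1}4\cdot2^{14(k+l)}\,e^{-16(k+l)}\le4\sum_{k,l\ge1}e^{-6(k+l)}<\frac12\ .
\]
In view of \eqref{prob1}, we can fix a choice for which item 1 holds and
\begin{equation}\label{grid}
|\Sigma_{\omega,\omega'}(t)|\le8\sqrt{k+l}\ \|h_k\|_2\le C\sqrt{kl}\ \,2^{-k/2}
\end{equation}
for all $k,l\ge1$, all distinct $\omega\in\Omega_k$ and $\omega'\in\Omega_l$, and all $t\in\mathcal T_k$.

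It remains to pass to arbitrary $t\ge0$. By \eqref{rela}, the function $\Sigma_{\omega,\omega'}$ is Lipschitz on $[0,\infty)$ with constant $\|h_k\|_1\le C$. Hence \eqref{grid} extends to the interval $[0,2\cdot16^k]$ with an additional error of at most $C2^{-k}$. Finally, \eqref{rela} gives $\re\la_n\ge\frac12\,8^{-k}$ for $n\in J_k$. For $t\ge2\cdot16^k$ we then have
\[
|\Sigma_{\omega,\omega'}(t)|\le\|h_k\|_1\,e^{-2^k}\le C\,2^{-k}\ .
\]
This proves \eqref{kernel}. \qed

{\small
\begin{thebibliography}{99}

\bibitem{BF} J.~J. Benedetto and M. Fickus, Finite normalized tight frames, Adv. Comput. Math. 18 (2003), 357--385.

\bibitem{Bh} R. Bhatia, Matrix Analysis, Springer, 1997.

\bibitem{BJ} M. Bownik and J. Jasper, Diagonals of self-adjoint operators III: the kernel problem for compact operators, arXiv:2612.05837.

\bibitem{Br} M. Brion, Sur l'image de l'application moment, Lecture Notes in Math. 1296, Springer, 1987, 177--192.

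\bibitem{CFKLT} P.~G. Casazza, M. Fickus, J. Kova\v cevi\'c, M.~T. Leon and J.~C. Tremain, A physical interpretation of tight frames, in: Harmonic Analysis and Applications, Birkh\"auser, 2006, 51--76.

\bibitem{CFK} J.~A. Ch\'avez-Dom\'inguez, D. Freeman and K. Kornelson, Frame potential for finite-dimensional Banach spaces, Linear Algebra Appl. 578 (2019), 1--26.

\bibitem{Da} A.~M. Davie, The approximation problem for Banach spaces, Bull. London Math. Soc. 5 (1973), 261--266.

\bibitem{Day} M.~M. Day, On the basis problem in normed spaces, Proc. Amer. Math. Soc. 13 (1962), 655--658.

\bibitem{En1} P. Enflo, A counterexample to the approximation problem in Banach spaces, Acta Math. 130 (1973), 309--317.

\bibitem{En2} P. Enflo, A Banach space with basis constant $>1$, Ark. Mat. 11 (1973), 103--107.

\bibitem{FMP} M. Fickus, J.~D. Marks and M.~J. Poteet, A generalized Schur--Horn theorem and optimal frame completions, Appl. Comput. Harmon. Anal. 40 (2016), 505--528.

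\bibitem{HKR} P. H\'ajek, T. Kania and T. Russo, Separated sets and Auerbach systems in Banach spaces, Trans. Amer. Math. Soc. 373 (2020), 6961--6998.

\bibitem{Ho} W. Hoeffding, Probability inequalities for sums of bounded random variables, J. Amer. Statist. Assoc. 58 (1963), 13--30.

\bibitem{JRZ} W.~B. Johnson, H.~P. Rosenthal and M. Zippin, On bases, finite dimensional decompositions and weaker structures in Banach spaces, Israel J. Math. 9 (1971), 488--506.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, Classical Banach Spaces I, Springer, 1977.

\bibitem{LP} G. Lumer and R.~S. Phillips, Dissipative operators in a Banach space, Pacific J. Math. 11 (1961), 679--698.

\bibitem{MRS} P.~G. Massey, M.~A. Ruiz and D. Stojanoff, Optimal frame completions with prescribed norms for majorization, J. Fourier Anal. Appl. 20 (2014), 1111--1140. Theorem numbers refer to the arXiv version.

\bibitem{Ne} L. Ness, A stratification of the null cone via the moment map (with an appendix by D. Mumford), Amer. J. Math. 106 (1984), 1281--1329.

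\bibitem{Pe1} A. Pe\l czy\'nski, Any separable Banach space with the bounded approximation property is a complemented subspace of a Banach space with a basis, Studia Math. 40 (1971), 239--243.

\bibitem{Pe2} A. Pe\l czy\'nski, All separable Banach spaces admit for every $\varepsilon>0$ fundamental total and bounded by $1+\varepsilon$ biorthogonal sequences, Studia Math. 55 (1976), 295--304.

\bibitem{Si} I. Singer, Bases in Banach Spaces I, Springer, 1970.

\end{thebibliography}
}

\end{document}
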